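\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Exp}{Exp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Coexpansion, Cocycle Superrigidity and Local Rigidity]
{Coexpansion, Cocycle Superrigidity and Local Rigidity for Representation Varieties of Free Groups}
\author{Claude}
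\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a compact connected Lie group and $n\geq5$. We prove that the action of $\Aut(F_n)$ on $\Hom(F_n,K)=K^n$ is smoothly locally rigid, and that its H\"older continuous and smooth real cocycles are coboundaries in the same class. Its measurable cocycles with countable targets are all cohomologous to homomorphisms if and only if $K$ is simply connected. For non-abelian $K$ these actions are not affine and contain no Anosov element. The analytic tool is an extension of the cocycle rigidity theorem of Katok and Spatzier to all volume preserving actions of Kazhdan groups that expand every covector with positive probability, in a uniform sense.
\end{abstract}
\maketitle

\section{Introduction}

Popa's cocycle superrigidity theorem \cite{Popa} implies that over a Bernoulli shift of an infinite group with property (T), every measurable cocycle with countable target is cohomologous to a homomorphism. Chung and Jiang \cite{CJ1} and Cohen \cite{Coh} found the topological counterpart for full shifts over one-ended groups. In \cite{CJ2}, Chung and Jiang treated H\"older continuous cocycles over full shifts, for a class of groups that includes $\Aut(F_n)$, $n\geq3$.

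The model for the H\"older theory is the theorem of Katok and Spatzier \cite{KS}: over a standard Anosov action of $\Z^k$, $k\geq2$, H\"older and smooth cocycles into $\R^l$ are cohomologous to homomorphisms. The problem posed in \cite{CJ2} is to carry this over to hyperbolic actions of other groups, with shifts as a test case. On manifolds, cocycle rigidity is also the linear step towards local rigidity of the action itself. Local rigidity is known for algebraic actions of higher rank abelian groups \cite{KS2,DK}, for affine actions of higher rank lattices \cite{FM2}, and for isometric actions of groups with property (T) \cite{FM1}.

The group $\Aut(F_n)$ has a classical family of smooth actions outside these classes. For a compact connected Lie group $K$, it acts on
\[
K^n=\Hom(F_n,K)\qquad\text{by}\qquad \phi\cdot x=x\circ\phi^{-1},
\]
and preserves Haar measure. When $K$ is a circle, this is the linear action of $GL_n(\Z)$ on the torus; its rigidity is studied in \cite{Hur,KL,PV}. When $K$ is non-abelian, the action is not affine, and no element is Anosov, since all of them commute with conjugation by $K$. Goldman \cite{Gol} and Gelander \cite{Gel} proved ergodicity for $n\geq3$. The question whether these actions are locally rigid goes back at least to Fisher's survey \cite{Fis}. We answer it for $n\geq5$, and show that the conclusions of Katok--Spatzier and of Popa hold as well.

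\begin{thm}\label{main}
Let $K$ be a compact connected Lie group and $n\geq5$. The action of $\Gamma=\Aut(F_n)$ on $M=K^n$ has the following properties.

(1) It is locally rigid. That is, there is an integer $\ell$ such that every action $\alpha$ of $\Gamma$ by $C^\infty$ diffeomorphisms of $M$ which is sufficiently $C^\ell$-close to the standard action on a finite generating set is conjugate to it by a $C^\infty$ diffeomorphism. The conjugacy tends to the identity in $C^1$ as $\alpha$ tends to the standard action in $C^\ell$.

(2) Every H\"older continuous (respectively, smooth) cocycle $c:\Gamma\times M\to\R^l$ has the form $c(g,x)=b(gx)-b(x)$ with $b$ H\"older continuous (respectively, smooth).

(3) All measurable cocycles $\Gamma\times M\to H$, for all countable groups $H$, are cohomologous to homomorphisms if and only if $K$ is simply connected.
\end{thm}

In (1), the perturbation need not preserve a measure or commute with $K$. Parts (1) and (2) rest on a general theorem, in which hyperbolicity is required only in the following weak form. For a diffeomorphism $g$ and a covector $v\in T_x^*M$, write $gv=v\circ(D_xg)^{-1}$.

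\begin{definition}\label{coexp}
An action of a group $G$ by $C^\infty$ diffeomorphisms of a closed Riemannian manifold $M$ is \emph{coexpanding} if there is $\delta>0$ such that, for every $L\geq1$, some finitely supported probability measure $\nu$ on $G$ satisfies
\[
\nu\{g:\ |gv|\geq L|v|\}\geq\delta\qquad\text{for all }v\in T^*M.
\]
\end{definition}

Any action with an Anosov element is coexpanding. However, no rate of expansion is prescribed, and no element has to admit an invariant splitting.

\begin{thm}\label{general}
Let a finitely generated group $G$ act on a closed connected manifold $M$, preserving a smooth volume. Suppose that the action is coexpanding and that $H^1(G,L^2_0(M))=0$; the latter holds whenever $G$ has property (T). Then the action is ergodic, and every $\theta$-H\"older cocycle $G\times M\to\R^l$, $0<\theta<1$, is cohomologous to a homomorphism by a transfer map which is H\"older of every exponent less than $\theta$. If the cocycle is smooth, so is the transfer map.
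\end{thm}

The proof of Theorem \ref{main} recovers the group law of $K$ from the dynamics. The coordinate $x_i$ is invariant under a copy of $\Aut(F_{n-1})$, and a quantitative form of Theorem \ref{general} shows that it persists, to first order, under perturbation. A perturbed Nielsen move $x_1\mapsto x_1x_2$ is then a perturbed multiplication on $K$. One relation in $\Gamma$ makes this multiplication associative, and averaging over $K$ removes the perturbation.

Several ingredients have earlier sources. Property (T) was used to make invariant foliations persist by T\"or\"ok \cite{Tor} and by Fisher and Margulis \cite{FM1,FM2}. Definition \ref{coexp} is a relative of the weak hyperbolicity of Margulis and Qian \cite{MQ} and of the coexpansion on average of DeWitt and Dolgopyat \cite{DD}, who also exploit it by pseudodifferential methods. The passage from the linear to the nonlinear problem is a KAM scheme in the style of Damjanovi\'c and Katok \cite{DK}. The use of a commuting compact group in part (3) follows Ioana \cite{Io} and Furman \cite{Fur}.

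The paper is arranged as follows. Section 2 collects the background. Section 3 proves a frequency estimate for coexpanding actions and shows that $\Aut(F_n)$ is coexpanding on $K^n$. Sections 4 and 5 prove Theorems \ref{general} and \ref{main}. Section 6 contains examples and the cases left open.

\section{Preliminaries}

Throughout, $G$ has a finite symmetric generating set $S$ containing $e$, and balls in $G$ are centred at $e$. Constants $C$ depend only on the action and on parameters that have been fixed. Constants $C_r$ may also depend on $r$.

\subsection{Cocycles and property (T)}
A \emph{cocycle} over $G\curvearrowright M$ is a map $c:G\times M\to H$ with $c(gh,x)=c(g,hx)c(h,x)$. For $\beta:M\to H$, the cocycle
\[
c^\beta(g,x)=\beta(gx)c(g,x)\beta(x)^{-1}
\]
is \emph{cohomologous} to $c$, with \emph{transfer map} $\beta$. Identities between measurable maps are meant almost everywhere.

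Let $G$ act by bounded operators on a real Hilbert space $V$. For $b\in V$ put $db(g)=gb-b$. An \emph{$\eps$-cocycle} on a ball $B$ is a map $u:B\to V$ with
\[
\|u(gh)-u(g)-gu(h)\|\leq\eps\qquad\text{whenever }g,h,gh\in B.
\]
Then $u-db$ is again an $\eps$-cocycle. Induction on word length gives
\begin{equation}\label{ball}
\max_{g\in B}\|u(g)\|\leq C\big(\eps+\max_{s\in S}\|u(s)\|\big),
\end{equation}
with $C$ depending on $B$. A norm of $u$ always means the maximum over $g\in B$ of that norm of $u(g)$.

Suppose now that the representation is orthogonal. Let $\Pi$ be the projection onto the invariant vectors and $P=|S|^{-1}\sum_{s\in S}s$. There is \emph{spectral gap} if $\|P-\Pi\|<1$, or equivalently if $\|b-\Pi b\|\leq C\max_{s\in S}\|sb-b\|$ for all $b$. By the open mapping theorem, this holds when $H^1(G,V)=0$. If $G$ has property (T), then $H^1(G,V)=0$ for every orthogonal representation \cite[Theorem 2.12.4]{BHV}. In the presence of spectral gap we put
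\begin{equation}\label{bu}
\bar u=|S|^{-1}\sum_{s\in S}u(s),\qquad b_u=-\sum_{k\geq0}P^k(1-\Pi)\bar u.
\end{equation}
The average of $u-db_u$ over $S$ is $\Pi\bar u$. If $u=db$, then $b_u=b-\Pi b$.

The next two consequences of property (T) are standard; for the second see \cite{Popa,Io,Fur}.

\begin{lem}\label{almost}
Let $G$ have property (T) and let $V$ be orthogonal. For every sufficiently large ball $B$ there is $C$ such that $\|u-db_u\|\leq C\eps$ for all $\eps$-cocycles $u$ on $B$.
\end{lem}
\begin{proof}
By \eqref{ball}, it suffices to find one ball for which the bound holds on $S$. If there is none, then after rescaling we obtain $(1/j)$-cocycles $w_j=u_j-db_{u_j}$ on the balls of radius $j$, with $\max_S\|w_j(s)\|=1$ and $\bar w_j$ invariant. They define a nonzero cocycle $w$ in an ultrapower of $V$, and $\bar w$ is invariant. By property (T), $w=d\xi$ for some $\xi$. The vector $\bar w=(P-1)\xi$ is both invariant and orthogonal to the invariant vectors, so $P\xi=\xi$. Thus $\xi$ is invariant and $w=0$, a contradiction.
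\end{proof}

\begin{lem}\label{open}
Let $G$ have property (T) and act ergodically on a standard probability space $X$, preserving the measure. Let $H$ be countable. Then the cohomology classes of cocycles $G\times X\to H$ are open for convergence in measure. In particular, there are countably many of them.
\end{lem}
\begin{proof}
Given cocycles $c,c'$, let $G$ act on $X\times H$ by $g(x,h)=(gx,c'(g,x)hc(g,x)^{-1})$. If $c$ and $c'$ are close, then $1_{X\times\{e\}}$ is almost invariant, and so is close to an invariant $\xi\in L^2(X\times H)$. The set of $x$ for which $|\xi(x,\cdot)|$ has a unique maximum point $\beta(x)$ is invariant and has positive measure. Hence it is conull, and $c'=c^\beta$. Countability follows from separability.
\end{proof}

\subsection{Frequency cut-offs}\label{cutoffs}
Let $G$ act on a closed manifold $M$, preserving a smooth volume. Choose a metric with this Riemannian volume, normalized to mass one, and let $\Delta\geq0$ be its Laplacian. Put $gf=f\circ g^{-1}$ and $\|f\|_{H^r}=\|(1+\Delta)^{r/2}f\|_2$. Fix a smooth $\chi:\R\to[0,1]$ which equals $1$ on $[-1,1]$ and is supported in $(-4,4)$. For $t>0$ set
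\[
\chi_t=\chi(\Delta/t^2),\qquad \omega_p(f,t)=\|(1-\chi_t)f\|_p.
\]
We use the following standard facts, for $t\geq1$; see \cite{Tri}, \cite[Chapters 13 and 14]{Zw} and \cite[Appendix E]{DZ}.

(F1) There is $C_\chi\geq1$ bounding the norms of $\chi_t$ and $t^{-2}\Delta\chi_t$ on every $L^p$, $1\leq p\leq\infty$. The heat semigroup consists of contractions of every $L^p$.

(F2) We have $\omega_2(f,t)\leq t^{-r}\|f\|_{H^r}$, and $\omega_p(f,t)\leq Ct^{-\theta}\|f\|_{C^\theta}$ for $0<\theta<1$. Conversely, if $\omega_p(f,t)=O(t^{-\theta})$ with $\dim M/p<\theta<1$, then $f\in C^{\theta-\dim M/p}$. If $\omega_2(f,t)=O(t^{-r})$ for all $r$, then $f$ is smooth.

(F3) For a Schwartz function $z$, the operator $g^{-1}z(\Delta/t^2)g$ is a semiclassical pseudodifferential operator with parameter $1/t$, order $-\infty$ and principal symbol $z(|gv|^2)$. An operator of order $0$ with principal symbol $a$ has $L^2$-norm at most $\sup|a|+o(1)$ as $t\to\infty$.

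(F4) Write $O(t^{-\infty})$ for an operator whose kernel is $O(t^{-r})$ in $C^\infty$ for every $r$. A product of two operators with disjoint microsupports is $O(t^{-\infty})$. If $A$ and $D$ have order $0$ and $D$ is elliptic on the microsupport of $A$, then $A=QD+O(t^{-\infty})$ for some $Q$ of order $0$ whose microsupport lies in that of $A$.

\subsection{Nielsen moves}\label{nielsen}
We describe an element of $\Gamma=\Aut(F_n)$ by its effect on $n$-tuples in an arbitrary group, listing only the coordinates that change:
\[
R_{ij}:x_i\mapsto x_ix_j,\qquad L_{ij}:x_i\mapsto x_jx_i,\qquad I_i:x_i\mapsto x_i^{-1}.
\]
Products are compositions of maps. By Nielsen's theorem, $\Gamma$ is generated by $R_{12}$, $I_2$ and the permutation group $\fS_n$. It is also generated by $I_1$ and all the $R_{ij}$ and $L_{ij}$. Associativity gives the relations
\begin{equation}\label{pent}
R_{12}R_{23}=R_{23}R_{13}R_{12},\qquad L_{12}L_{23}=L_{23}L_{13}L_{12}.
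\end{equation}
Let $\Gamma_i\cong\Aut(F_{n-1})$ be the automorphism group of the free factor obtained by omitting the $i$-th generator. It acts on $K^n=K^{n-1}\times K$ by the standard action times the identity on $x_i$. Define $\Gamma_{ij}\cong\Aut(F_{n-2})$ in the same way, omitting two generators.

We need three known results.
\begin{itemize}
\item $\Aut(F_m)$ has property (T) for $m\geq4$. This is \cite{KNO} for $m=5$, \cite{KKN} for $m\geq6$, and \cite{Nit} for $m=4$. The last case enters Theorem \ref{main} only when $n=5$.
\item For every compact connected Lie group $K$ and $m\geq3$, the action of $\Aut(F_m)$ on $K^m$ is ergodic \cite{Gel}.
\item Almost every pair of elements of $K$ generates a dense subgroup; see \cite{Gel}.
\end{itemize}

Give $K$ a bi-invariant metric, and identify its tangent and cotangent spaces with the Lie algebra $\fk$ by right translations. The derivative of multiplication at $(x,y)$ is then
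\begin{equation}\label{mult}
(\xi,\zeta)\mapsto\xi+\Ad_x\zeta.
\end{equation}

\section{Coexpansion, regularity of transfer maps and spectral gap}

\subsection{Regularity of transfer maps}
In this subsection the action of $G$ on $M$ preserves volume and is coexpanding. When $p=2$, the three lemmas below and their proofs apply equally to functions with values in a Hilbert space. The point of the first lemma is that $C_0$ does not depend on $L$.

\begin{lem}\label{key}
Let $2\leq p<\infty$. There is $C_0\geq2$ such that for every $L\geq1$ there are a finite set $F\subset G$ and constants $C_r$ with
\[
\omega_p(f,t)\leq C_0\max_{g\in F}\omega_p(gf,Lt)+C_rt^{-r}\|f\|_p
\]
for all $f\in L^p(M)$, $t\geq1$ and $r>0$.
\end{lem}
\begin{proof}
Let $\delta$ be as in Definition \ref{coexp}. Choose $\kappa>0$ and then $N$ so that
\[
\rho:=(1-\delta/2)^{2/p}(1+\kappa C_\chi)<1,\qquad (1+C_\chi)\rho^N\leq1/2.
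\]
For $y\geq0$ put $z(y)=1-(1-e^{-\kappa y})(1-\chi(y))$, and let $Z_t=z(\Delta/t^2)$. Then
\[
Z_t=e^{-\kappa\Delta/t^2}+\int_0^\kappa e^{-s\Delta/t^2}\,t^{-2}\Delta\chi_t\,ds,
\]
so $Z_t$ has norm at most $1+\kappa C_\chi$ on every $L^q$. We have $0\leq z\leq1$, and there is $Y\geq1$ with $z(y)\leq1/2$ for $y\geq Y^2$.

Given $L$, take $\nu$ from Definition \ref{coexp} for the factor $4LY$. Let $F$ be its support, and put
\[
T=\sum_{g\in F}\nu(g)\,g^{-1}Z_{Lt}\,g.
\]
This operator also has norm at most $1+\kappa C_\chi$ on every $L^q$. Its principal symbol is $\sum_g\nu(g)z(|gv|^2/L^2)$, which lies in $[0,1-\delta/2]$ when $|v|\geq1/4$. The microsupport of $1-\chi_t$ lies in $\{|v|\geq1\}$. By (F4) there is $Q$, with microsupport in the same set, such that
\begin{equation}\label{param}
1-\chi_t=Q(1-T)+O(t^{-\infty}).
\end{equation}

We now bound $Q$ on $L^p$ independently of $L$. Put $W=(1-\chi_{t/4})T^N$. For large $t$, (F3) gives $\|W\|_{2\to2}\leq2(1-\delta/2)^N$. Also $\|W\|_{\infty\to\infty}\leq(1+C_\chi)(1+\kappa C_\chi)^N$. By the Riesz--Thorin theorem, $\|W\|_{p\to p}\leq1/2$. Multiply \eqref{param} on the right by $\sum_{k<N}T^k$ and use $Q\chi_{t/4}=O(t^{-\infty})$. This gives
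\[
Q(1-W)=(1-\chi_t)\sum_{k<N}T^k+O(t^{-\infty}).
\]
Hence, for $t\geq t_0(L)$,
\[
\|Q\|_{p\to p}\leq2N(1+C_\chi)(1+\kappa C_\chi)^N+1=:C_0/2.
\]
Finally, $\|(1-T)f\|_p\leq2\max_{g\in F}\omega_p(gf,Lt)$ by the definition of $z$. So \eqref{param} proves the lemma for $t\geq t_0(L)$. For smaller $t$, enlarge $C_r$.
\end{proof}

Iterating this estimate turns any positive amount of regularity of $b$ into the regularity of $db$.

\begin{lem}\label{boot}
Let $2\leq p<\infty$ and $\eta>0$. There are a finite set $F\subset G$ and constants $C,C_r$ with the following property. Suppose that $r\geq\eta$, $0\leq\eps\leq a$, $\|b\|_p\leq A$, and
\[
\omega_p(b,t)\leq at^{-\eta},\qquad \omega_p(gb-b,t)\leq\eps+At^{-r}\qquad(g\in F,\ t\geq1).
\]
Then $\omega_p(b,t)\leq C\eps^{9/10}a^{1/10}+C_rAt^{-r}$ for all $t\geq1$.
\end{lem}
\begin{proof}
Apply Lemma \ref{key} with $L^\eta=C_0^{10}$. It gives
\[
\omega_p(b,t)\leq C_0\,\omega_p(b,Lt)+C_0\eps+C_rAt^{-r}.
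\]
Since $C_0L^{-r}\leq1/2$, after $k$ iterations we have
\[
\omega_p(b,t)\leq C_0^{-9k}a+2C_0^k\eps+2C_rAt^{-r}.
\]
If $\eps>0$, take the least $k\geq0$ with $C_0^{10k}\geq a/\eps$. If $\eps=0$, let $k\to\infty$.
\end{proof}

Spectral gap supplies the initial regularity.

\begin{lem}\label{initial}
Suppose that $L^2(M)$ has spectral gap. Let either $2\leq p<\infty$ and $E=C^\theta$ with $0<\theta<1$, or $p=2$, $E=H^1$ and $\theta=1$. There is $\eta\in(0,\theta]$ such that, for $f\in E$ with $\Pi f=0$, the function $b=\sum_{k\geq0}P^kf$ satisfies
\[
\|b\|_p\leq C\|f\|_p,\qquad \omega_p(b,t)\leq Ct^{-\eta}\|f\|_E\qquad(t\geq1).
\]
\end{lem}
\begin{proof}
The norm of $P^k-\Pi$ decays exponentially on $L^2$ and is at most $2$ on $L^\infty$. Hence $\|P^kf\|_p\leq2\lambda^k\|f\|_p$ for some $\lambda<1$. This gives the first bound. Let $D\geq1$ bound the norm of $P$ on $E$. By (F1) and (F2), for $0<\sigma<1$,
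\[
\omega_p(P^kf,t)\leq C\min(\lambda^k,D^kt^{-\theta})\|f\|_E
\leq C(\lambda^{1-\sigma}D^\sigma)^k\,t^{-\sigma\theta}\|f\|_E.
\]
Choose $\sigma$ with $\lambda^{1-\sigma}D^\sigma<1$ and sum over $k$.
\end{proof}

\subsection{Coexpansion and spectral gap for $\Aut(F_n)$}
Coexpansion has to hold at every representation, including those with finite or abelian image. The following argument treats all of them at once.

\begin{proposition}\label{autco}
For $n\geq3$ and every compact connected Lie group $K$, the action of $\Aut(F_n)$ on $M=K^n$ is coexpanding, and $L^2(M)$ has spectral gap.
\end{proposition}
\begin{proof}
Write a covector at $x$ as $v=(v_1,\dots,v_n)\in\fk^n$, and put $A_j=\Ad_{x_j}$. By \eqref{mult}, the maps $L_{1j}$ and $L_{1j}^{-1}$ send $(v_1,v_j)$ to
\begin{equation}\label{cot}
(A_jv_1,\ v_j-A_jv_1)\qquad\text{and}\qquad(A_j^{-1}v_1,\ v_j+v_1),
\end{equation}
respectively, and fix the other components. Let $\mu$ be the uniform measure on $\{L_{12}^{\pm1},L_{13}^{\pm1}\}$. These four maps preserve the closed set $Y=\{|v_1|=1\}\subset T^*M$.

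\emph{There is no $\mu$-stationary probability measure on $Y$.} Suppose that $m$ is one. The coordinates $x_2,x_3$ are invariant, so after disintegrating we may assume that they are constant. Let $U\neq0$ be the span of the support of the distribution of $v_1$. It is invariant under $A_2$ and $A_3$. Since $2\dim U>\dim U$, there is a nonzero pair $(\xi_2,\xi_3)\in U^2$ with
\[
(1-A_2^{-1})\xi_2+(1-A_3^{-1})\xi_3=0.
\]
Put $X=\langle v_2,\xi_2\rangle+\langle v_3,\xi_3\rangle$. By \eqref{cot}, the increments of $X$ under the four maps are $-\langle v_1,A_j^{-1}\xi_j\rangle$ and $\langle v_1,\xi_j\rangle$, for $j=2,3$. They are bounded, and their sum is zero.

Let $\psi=\sqrt{1+X^2}$. Apply stationarity to $\min(\psi,k)$ and let $k\to\infty$. The increments are uniformly bounded, so
\[
\int\sum_g\mu(g)(\psi\circ g-\psi)\,dm=0.
\]
By strict convexity, the integrand is positive unless all four increments of $X$ vanish. Thus $\langle v_1,\xi_2\rangle=\langle v_1,\xi_3\rangle=0$ almost everywhere. Since $\xi_2,\xi_3\in U$, both are zero, a contradiction.

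\emph{Coexpansion.} Put $\mu_k=k^{-1}\sum_{j<k}\mu^{*j}$. For every $L$ we have
\begin{equation}\label{escape}
\sup_{v\in Y}\ \mu_k\{g:\ |gv|\leq L\}\longrightarrow0\qquad(k\to\infty).
\end{equation}
Indeed, $\{v\in Y:|v|\leq L\}$ is compact. If \eqref{escape} failed, some sequence of measures $\mu_k*\delta_{v^{(k)}}$ would have a nonzero vague limit point, and this would be a finite stationary measure.

By homogeneity, for large $k$ every covector satisfies $|gv|\geq L|v_1|$ with $\mu_k$-probability at least $1/2$. There is a similar measure for each index $i$, and every $v$ has $|v_i|\geq|v|/\sqrt n$ for some $i$. Averaging these $n$ measures proves coexpansion, with $\delta=1/(2n)$.

\emph{Spectral gap.} Otherwise there is an almost invariant sequence of unit vectors $f_j\in L^2_0(M)$. By ergodicity, $f_j\to0$ weakly. A subsequence has a microlocal defect measure \cite{Ger}. This is a probability measure $m$ on the bundle of rays in $T^*M$ such that $\langle Af_j,f_j\rangle\to\int a\,dm$ for every classical pseudodifferential operator $A$ of order $0$ with principal symbol $a$. Comparing $A$ with $g^{-1}Ag$ shows that $m$ is invariant.

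Let $\varphi_i(v)=|v_i|/|v|$. By \eqref{escape}, $\sum_g\mu_k(g)\,\varphi_1\circ g\to0$ uniformly, so $\int\varphi_1\,dm=0$. The same holds for every $\varphi_i$. This is impossible, because $\sum_i\varphi_i^2=1$.
\end{proof}

\section{Proof of Theorem \ref{general}}

\begin{proof}[Proof of Theorem \ref{general}]
The hypothesis on $H^1$ gives spectral gap. Suppose that $b\in L^2(M)$, $\Pi b=0$, and $u=db$ takes values in $C^\theta$. Then $b=b_u$ and $\Pi\bar u=0$. For every $p\in[2,\infty)$, Lemma \ref{initial} gives $b\in L^p$ and $\omega_p(b,t)=O(t^{-\eta})$ for some $\eta\in(0,\theta]$. Lemma \ref{boot}, with $\eps=0$ and $r=\theta$, improves this to $O(t^{-\theta})$. Letting $p\to\infty$ in (F2), we see that $b$ is H\"older of every exponent less than $\theta$. If $u$ takes smooth values, the same argument with $p=2$ and all $r$ shows that $b$ is smooth.

For smooth $f$, apply this to $b=f-\Pi f$. It shows that the invariant function $\Pi f$ is smooth. Its differential at any point has a bounded orbit, and so vanishes by coexpansion. Thus $\Pi f$ is constant for all smooth $f$, and the action is ergodic.

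Now let $c$ be a cocycle. We may assume $l=1$. The map $\phi(g)=\int c(g,x)\,dx$ is a homomorphism, and $u(g)=c(g^{-1},\cdot)-\phi(g^{-1})$ is a cocycle in $L^2_0(M)$. So $u=db$ for some $b\in L^2_0(M)$, that is,
\[
c(g,x)=\phi(g)+b(gx)-b(x).
\]
The first paragraph gives the regularity of $b$. By continuity, the equation holds everywhere.
\end{proof}

Local rigidity requires a version for approximate cocycles that depend on a parameter. The series \eqref{bu} need not be smooth in that case, so we truncate it at a frequency chosen in terms of $u$.

\begin{proposition}\label{tame}
In the setting of Theorem \ref{general}, suppose that $G$ has property (T), and let $G$ act trivially on a closed Riemannian manifold $N$. For every sufficiently large ball $B$ the following holds. Let $u:B\to C^\infty(M\times N)$ be an $\eps$-cocycle for the $L^2$-norm, with $0<\eps\leq a$ and $\|u\|_{H^1}\leq a$. Then there is $b\in C^\infty(M\times N)$ with
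\begin{equation}\label{split}
\|u-db\|_2\leq C\eps^{9/10}a^{1/10},\qquad
\|b\|_{H^r}\leq C_r\|u\|_{H^{r+1}}\quad\text{for all }r\geq0.
\end{equation}
\end{proposition}
\begin{proof}
Regard functions on $M\times N$ as $L^2(N)$-valued functions on $M$. By ergodicity, $\Pi$ is integration over $M$. Lemma \ref{initial} gives $\|b_u\|_2\leq C\|u\|_2$ and $\omega_2(b_u,t)\leq Cat^{-\eta}$.

Take $B$ large enough for Lemma \ref{almost}, and containing the set $F$ of Lemma \ref{boot}. Then $\|u-db_u\|_2\leq C\eps$. Hence, for $g\in F$,
\[
\omega_2(gb_u-b_u,t)\leq C\eps+t^{-r}\|u\|_{H^r}.
\]
By Lemma \ref{boot}, for all $r\geq1$,
\[
\omega_2(b_u,t)\leq\eps'+C_rt^{-r}\|u\|_{H^r},\qquad \eps':=C\eps^{9/10}a^{1/10}.
\]
Here $\eps'$ does not depend on $r$. Moreover $\|\Delta_N^{r/2}b_u\|_2\leq C\|u\|_{H^r}$, since $P$ and $\Pi$ commute with $\Delta_N$.

Let $E_j$ be the spectral projection of $\Delta_M+\Delta_N$ onto $[4^j,\infty)$. On a joint eigenspace in its range, one of the two eigenvalues is at least $4^j/2$. The last two bounds therefore give
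\[
\|E_jb_u\|_2\leq\eps'+C_r2^{-jr}\|u\|_{H^r}\qquad(j\geq0,\ r\geq1).
\]
Let $J\geq0$ be the least integer with $\|E_Jb_u\|_2\leq2\eps'$, and put $b=(1-E_J)b_u$. Then $\|b-b_u\|_2\leq2\eps'$, which gives the first estimate in \eqref{split}. For $j<J$ we have $\eps'<\|E_jb_u\|_2/2$, so $\|E_jb_u\|_2\leq2C_r2^{-jr}\|u\|_{H^r}$ for every $r\geq1$. Consequently
\[
\|b\|_{H^r}\leq C_r\Big(\|b_u\|_2+\sum_{j<J}2^{jr}\|E_jb_u\|_2\Big)\leq C_r\|u\|_{H^{r+1}}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}

From now on $n\geq5$, $\Gamma=\Aut(F_n)$ and $M=K^n$. Part (2) follows from Theorem \ref{general} and Proposition \ref{autco}, since a group with property (T) has no nonzero homomorphism to $\R$. Let $S$ consist of all permutations, all $I_i$ and all $R_{ij}^{\pm1}$. Its intersections with $\Gamma_i$ and $\Gamma_{ij}$ generate these subgroups.

\subsection{The linearized equation}
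A vector field on $M$ is a map $X=(X_1,\dots,X_n):M\to\fk^n$. The group acts on vector fields by $g_*X=(Dg\,X)\circ g^{-1}$. This action is not orthogonal. However,
\begin{equation}\label{comp}
(g_*X)_i=X_i\circ g^{-1}\quad(g\in\Gamma_i),\qquad
(R_{12*}X)_1=(X_1+\Ad_{x_1}X_2)\circ R_{12}^{-1}.
\end{equation}

\begin{proposition}\label{vect}
There is a ball $B\subset\Gamma$ with the following property. Let $u$ be an $\eps$-cocycle on $B$, for the $L^2$-norm, with values in the smooth vector fields on $M$. Suppose that $0<\eps\leq a$ and $\|u\|_{H^1}\leq a$. Then some smooth vector field $b$ satisfies \eqref{split}.
\end{proposition}
\begin{proof}
Proposition \ref{tame} applies to $\Gamma_n$ acting on $K^{n-1}\times K$. Take $B$ of radius at least $3$, containing the ball of $\Gamma_n$ required there. Write $\approx$ for equality up to an error of $L^2$-norm at most $C\eps^{9/10}a^{1/10}$. We subtract three coboundaries from $u$, and call the result $u$ again each time.

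\emph{Step 1: permutations.} Put $b^{(1)}=-\frac1{n!}\sum_{w\in\fS_n}u(w)$. After subtracting $db^{(1)}$, we have
\begin{equation}\label{perm}
u(w)\approx0,\qquad u(wsw^{-1})\approx w_*u(s)\qquad(w\in\fS_n,\ s\in S).
\end{equation}

\emph{Step 2: coordinates.} By \eqref{comp}, the $n$-th component of $u$ on $\Gamma_n$ consists of $\dim K$ scalar $\eps$-cocycles. Proposition \ref{tame} gives a field $b'$, tangent to the last factor, with $u(s)_n\approx db'(s)_n$ for $s\in S\cap\Gamma_n$. By \eqref{perm}, $w_*b'\approx b'$ for $w\in\fS_{n-1}$. So the field
\[
b^{(2)}=\frac1{(n-1)!}\sum_{w\in\fS_n}w_*b'
\]
is $\fS_n$-invariant and satisfies $b^{(2)}_n\approx b'_n$. After subtracting $db^{(2)}$, we still have \eqref{perm}, and by symmetry
\begin{equation}\label{coord}
u(s)_i\approx0\qquad(s\in S\cap\Gamma_i,\ 1\leq i\leq n).
\end{equation}

\emph{Step 3: the shape of $u(R_{12})$.} If $s\in S$ commutes with $R_{12}$, then
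\[
u(R_{12})+R_{12*}u(s)\approx u(s)+s_*u(R_{12}).
\]
Suppose also that $s\in\Gamma_1$. Taking first components and using \eqref{comp} and \eqref{coord}, we get
\begin{equation}\label{comm}
u(R_{12})_1\circ s^{-1}-u(R_{12})_1\approx\big(\Ad_{x_1}u(s)_2\big)\circ R_{12}^{-1}.
\end{equation}
For $s\in S\cap\Gamma_{12}$, the right side is $\approx0$ by \eqref{coord}. The action of $\Gamma_{12}$ on $K^{n-2}$ is ergodic, and it has spectral gap by Proposition \ref{autco}. Hence $u(R_{12})_1$ is approximately equal to its average over $x_3,\dots,x_n$.

Now take $s=R_{32}$ in \eqref{comm}. The left side is $\approx0$ by what we have just proved. So $u(R_{32})_2\approx0$, and by \eqref{perm} we have $u(R_{ij})_j\approx0$ for all $i\neq j$. Define
\[
f(x_1,x_2)=\int u(R_{12})_1(R_{12}x)\,dx_3\cdots dx_n,
\]
and put $\tilde u(g)=u(g)\circ g$. We have shown that the $i$-th component of $\tilde u(R_{ij})$ is $\approx f(x_i,x_j)$, and that its other components are $\approx0$.

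\emph{Step 4: associativity.} The cocycle identity reads
\[
\tilde u(gh)(x)\approx\tilde u(g)(hx)+D_{hx}g\;\tilde u(h)(x).
\]
Apply it to the first relation in \eqref{pent} and take first components:
\[
f(x_1,x_2x_3)+\Ad_{x_1}f(x_2,x_3)\approx f(x_1x_2,x_3)+f(x_1,x_2).
\]
Put $\beta(y)=\int_Kf(y,z)\,dz$. Integration over $x_3$ gives
\[
f(x_1,x_2)\approx\beta(x_1)+\Ad_{x_1}\beta(x_2)-\beta(x_1x_2).
\]
Let $b^{(3)}(x)=(\beta(x_1),\dots,\beta(x_n))$. The right side above is the only nonzero component of $db^{(3)}(R_{12})\circ R_{12}$. Subtracting $db^{(3)}$ preserves \eqref{perm} and \eqref{coord}, and gives $u(R_{12})\approx0$.

\emph{Step 5: inversion.} By \eqref{coord}, $u(I_2)_i\approx0$ for $i\neq2$. The relation $R_{12}I_2R_{12}=I_2$ gives $R_{12*}u(I_2)\approx u(I_2)$. By \eqref{comp}, its first component shows that $u(I_2)_2\approx0$.

Thus $u\approx0$ on $\fS_n$, $R_{12}$ and $I_2$. By \eqref{perm} and the cocycle identity it is $\approx0$ on $S$, and by \eqref{ball} on $B$. Take $b=b^{(1)}+b^{(2)}+b^{(3)}$. Apart from the single use of Proposition \ref{tame}, every operation above is bounded on each $H^r$. So the second estimate in \eqref{split} also holds.
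\end{proof}

\subsection{Local rigidity}
For a vector field $X$ put $\Exp X(x)=\exp(X(x))\,x$, using the group structure of $K^n$. An action $\alpha$ near the standard one can be written as
\[
\alpha(g)=\Exp u(g)\circ g\qquad(g\in B).
\]
Let $|\cdot|_r$ denote the $C^r$-norm. Suppose that $|u|_1$ and $|X|_1$ are small. Then $h=\Exp X$ is a diffeomorphism; let $u'$ correspond to the action $h\alpha h^{-1}$. Taylor's formula applied to $\alpha(g_1g_2)=\alpha(g_1)\alpha(g_2)$ shows that $u$ is a $C|u|_1^2$-cocycle. Also
\begin{equation}\label{taylor}
|u'-(u-dX)|_0\leq C(|u|_1+|X|_1)^2,\qquad |u'|_r\leq C_r(1+|u|_r+|X|_r).
\end{equation}
The first bound is again Taylor's formula. The second is the usual tame estimate for composition and inversion of maps with bounded first derivatives \cite[Part II, \S2]{Ham}.

\begin{proof}[Proof of Theorem \ref{main}(1)]
Put $k=\dim M+2$ and $\ell=20k$. Suppose that $y=\|u\|_{H^k}$ is small. By the Sobolev embedding, $|u|_1\leq Cy$. Take $b$ from Proposition \ref{vect} with $\eps=Cy^2$ and $a=y$, or take $b=0$ if $y=0$. For $t\geq1$ let $X=\chi_tb$, where $\chi_t$ acts on each component. For $r\geq1$, \eqref{split} and the Sobolev embedding give
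\[
|X|_r\leq C_r\|u\|_{H^{r+k-1}},\qquad |X|_r\leq C_rt^k|u|_r,\qquad \|b-X\|_2\leq C_rt^{1-r}|u|_r.
\]
In particular $|X|_1\leq Cy$. By \eqref{split} and \eqref{taylor},
\begin{equation}\label{step}
\|u'\|_2\leq Cy^{19/10}+Ct^{1-\ell}|u|_\ell,\qquad 1+|u'|_r\leq C_rt^k(1+|u|_r).
\end{equation}
We also use the interpolation inequality $\|u\|_{H^j}\leq C_r\|u\|_2^{1-j/r}|u|_r^{j/r}$ for $j\leq r$.

Fix a small $e_0>0$ and put $e_{m+1}=e_m^{3/2}$. Starting from $\alpha_0=\alpha$, perform this step with $t=e_m^{-1/(4k)}$ to obtain $X_m$ and $\alpha_{m+1}$ from $\alpha_m$. We claim that
\[
\|u_m\|_2\leq e_m,\qquad 1+|u_m|_\ell\leq e_m^{-1}.
\]
This holds for $m=0$ if $\alpha$ is close enough to the standard action in $C^\ell$. If it holds for $m$, interpolation gives $\|u_m\|_{H^k}\leq Ce_m^{9/10}$, so the step can be performed. Then \eqref{step} gives
\[
\|u_{m+1}\|_2\leq Ce_m^{171/100}+Ce_m^3\leq e_{m+1},\qquad
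1+|u_{m+1}|_\ell\leq Ce_m^{-5/4}\leq e_{m+1}^{-1},
\]
provided that $e_0$ is small. This proves the claim.

For each $r$ we have $C_re_m^{-1/4}\leq e_m/e_{m+1}$ when $m$ is large. By \eqref{step}, the sequence $e_m(1+|u_m|_r)$ is therefore bounded. Interpolation with $r=4j$ gives $\|u_m\|_{H^j}=O(e_m^{1/2})$ for every $j$. Hence $\sum_m|X_m|_r<\infty$ for every $r$. In addition, $\sum_m|X_m|_1\leq Ce_0^{9/10}$.

It follows that $\Exp X_m\circ\dots\circ\Exp X_0$ converges in $C^\infty$ to a diffeomorphism $h$ at $C^1$-distance $O(e_0^{9/10})$ from the identity. Since $u_m\to0$, we have $h\alpha(g)h^{-1}=g$ for $g\in S$, and so for all $g\in\Gamma$. We may let $e_0\to0$ as $\alpha$ approaches the standard action.
\end{proof}

\subsection{Measurable cocycles}
Let $H$ be a countable group.

\begin{lem}\label{level}
(1) Let $f:K\to H$ be measurable, and let $D\subset K$ generate a dense subgroup. Suppose that for each $k\in D$ there are $p,q\in H$ with $f(ky)=pf(y)q$ for almost all $y$. Then $f$ is constant. The same holds for right translations.

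(2) Let $i,j,l$ be distinct and let $\beta:M\to H$ be measurable. Suppose that $\beta(gx)=p_g(x)\beta(x)q_g(x)$ for $g=L_{ij},L_{il}$, where $p_g,q_g$ do not depend on $x_i$. Then $\beta$ does not depend on $x_i$.
\end{lem}
\begin{proof}
In (1), the group $\langle D\rangle$ permutes the finitely many level sets of $f$ of maximal measure. A subgroup of finite index fixes one of them. This subgroup is dense because $K$ is connected, so that level set is conull. For (2), fix the other coordinates and apply (1) with $D=\{x_j,x_l\}$.
\end{proof}

Let $\Lambda_i$ be generated by $\Gamma_i$ and all the $L_{ij}$. It commutes with right translations of $x_i$. Call a cocycle $c$ \emph{$i$-flat} if $c(g,\cdot)$ does not depend on $x_i$ for any $g\in\Lambda_i$. It suffices to check this on generators of $\Lambda_i$. The property is preserved by transfer maps that do not depend on $x_i$.

\begin{lem}\label{flat}
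If $K$ is simply connected, then for each $i$, every cocycle $c:\Gamma\times M\to H$ is cohomologous to an $i$-flat one.
\end{lem}
\begin{proof}
Take $i=1$. For $m\neq1$, let $\Lambda^m$ be generated by $\Gamma_{1m}$ and the $L_{1j}$ with $j\neq1,m$. We first make $c$ independent of $x_1$ on $\Lambda^n$.

Write $M=M'\times K$. For $x\in M'$ and $k\in K$, let $xk$ denote right translation of the first coordinate. The group $\Lambda^n\subset\Gamma_n$ is ergodic on $M'$, by the last two results quoted in Section \ref{nielsen}. For almost every $y\in K$, the formula $c_y(g,x)=c(g,(x,y))$ defines a cocycle over $\Gamma_n\curvearrowright M'$. By Lemma \ref{open}, up to a null set $K$ is a countable union of measurable sets $Y$ of positive measure on which the class of $c_y$ is constant. Fix such a set $Y$ and a cocycle $c'$ in this class.

Consider the maps $(x,h)\mapsto(xk,F(x)h)$ of $M'\times H$, with $k\in K$ and $F:M'\to H$ measurable, such that
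\begin{equation}\label{lift}
F(gx)c'(g,x)=c'(g,xk)F(x)\qquad(g\in\Lambda^n).
\end{equation}
With convergence in measure for $F$, they form a Polish group $\widehat K$. The map $(k,F)\mapsto k^{-1}$ is a continuous homomorphism to $K$. Its image depends only on the class of $c'$.

The move $R_{1n}$ commutes with $\Lambda^n$ and sends $(x,y)$ to $(xy,y)$. So $c_y$ satisfies \eqref{lift} with $k=y$ and $F=c(R_{1n},(\cdot,y))$. Hence the image of $\widehat K$ contains almost every element of $Y$. A subgroup containing a set of positive measure is open, so the homomorphism is onto. Being a continuous surjection of Polish groups, it is an open map. Its kernel is discrete, because for $k=e$ the set $\{F=e\}$ is $\Lambda^n$-invariant, and so null or conull. Thus $\widehat K\to K$ is a covering.

Since $K$ is simply connected, the covering has a continuous homomorphic section. We obtain jointly measurable solutions $F_k(x)$ of \eqref{lift} with $F_{kk'}(x)=F_{k'}(xk)F_k(x)$. By Fubini's theorem, for almost every $z\in K$ the map $\beta(x)=F_{x_1^{-1}z}(x)$ satisfies $F_k(x)=\beta(xk)^{-1}\beta(x)$. Then \eqref{lift} says that $(c')^\beta$ is independent of $x_1$ on $\Lambda^n$. By the Jankov--von Neumann selection theorem, transfer maps from $c_y$ to $(c')^\beta$ can be chosen measurably in $y\in Y$. Doing this for each $Y$ makes $c$ independent of $x_1$ on $\Lambda^n$.

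By symmetry, for each $m\neq1$ there is $\beta_m$ such that $c^{\beta_m}$ is independent of $x_1$ on $\Lambda^m$. As $n\geq5$, the group $\Lambda^m\cap\Lambda^n$ contains two moves $L_{1j},L_{1l}$. By Lemma \ref{level}(2), $\beta_n\beta_m^{-1}$ is independent of $x_1$. So $c^{\beta_n}$ is independent of $x_1$ on every $\Lambda^m$, and these groups generate $\Lambda_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Let $K$ be simply connected. We first make $c$ flat for all indices at once. Suppose that $c$ is $i$-flat for all $i$ in a set $J$, and let $m\notin J$. By Lemma \ref{flat}, some $c^\beta$ is $m$-flat.

Let $i\in J$, let $k\in K$ act by right translation of $x_i$, and put $\beta_k(x)=\beta(xk)$. Choose distinct $j,l\notin\{i,m\}$. The moves $g=L_{mj},L_{ml}$ lie in $\Gamma_i$, so $c^{\beta_k}(g,x)=c^\beta(g,xk)$, which is independent of $x_m$. By Lemma \ref{level}(2), $\beta(xk)\beta(x)^{-1}$ is independent of $x_m$. Taking products, the same holds for all $k\in K^J$.

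By Fubini's theorem, for almost every $z\in K^J$ the map $\beta'(x)=\beta(z,x_{J^c})$ is such that $\beta'\beta^{-1}$ is independent of $x_m$. So $c^{\beta'}$ is $m$-flat. It is still $i$-flat for $i\in J$, since $\beta'$ does not depend on these coordinates. By induction, we may assume that $c$ is $i$-flat for every $i$.

Now $c(L_{ij},x)=f_{ij}(x_j)$ for some maps $f_{ij}:K\to H$. The second relation in \eqref{pent} gives
\[
f_{12}(x_3x_2)f_{23}(x_3)=f_{23}(x_3)f_{13}(x_3)f_{12}(x_2).
\]
By Lemma \ref{level}(1), $f_{12}$ is constant, and likewise every $f_{ij}$.

Next, $R_{12}$ commutes with $L_{13}$ and $L_{14}$. By Lemma \ref{level}(2), $c(R_{12},\cdot)$ is independent of $x_1$, and by flatness it depends only on $x_2$. The same applies to every $R_{ij}$. The first relation in \eqref{pent} and Lemma \ref{level}(1) then show that all $c(R_{ij},\cdot)$ are constant.

Finally, $c(I_1,\cdot)$ depends only on $x_1$, by flatness. The relations $I_1L_{1j}=R_{1j}^{-1}I_1$ and Lemma \ref{level}(2) show that it is constant. So $c$ is constant on a generating set, and is a homomorphism.

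Conversely, suppose that $K$ is not simply connected. It has a connected covering group $\widetilde K$ of finite degree greater than one. The action on $\widetilde K^n$ is a skew product over $K^n$, given by a cocycle into a finite symmetric group. If this cocycle were cohomologous to a homomorphism, then $\widetilde K^n$ would have a nontrivial finite factor. The action on $\widetilde K^n\times\widetilde K^n=(\widetilde K\times\widetilde K)^n$ would not be ergodic, contrary to \cite{Gel}.
\end{proof}

\section{Examples and remarks}

\begin{example}
An action containing an Anosov element $g$ is coexpanding: take $\nu$ uniform on $\{g^k,g^{-k}\}$ with $k$ large. In this case Theorem \ref{general} also follows from the classical regularity theory of Liv\v sic. More generally, suppose that the stable bundles of finitely many partially hyperbolic elements span $TM$, as in \cite{MQ}. Every unit covector has a restriction of norm bounded below to one of these bundles, so large powers of these elements show that the action is coexpanding.
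\end{example}

\begin{example}
Coexpansion passes to subgroups of finite index: multiply each $g$ on the left by a suitable coset representative. Hence Theorem \ref{main}(2) holds for every subgroup of finite index in $\Aut(F_n)$, already for $n\geq4$.
\end{example}

\begin{remark}
For $n=2$ and non-abelian $K$, the action is not coexpanding. The real part of a suitable character of $K$, evaluated at $[x_1,x_2]$, is a non-constant smooth invariant function, and its differential has bounded orbits.
\end{remark}

Our proof of local rigidity uses property (T) for $\Aut(F_{n-1})$ and spectral gap for $\Aut(F_{n-2})$. It also needs the perturbation to be small in many derivatives. We therefore leave the following cases open.

\begin{question}
Is the action of $\Aut(F_n)$ on $K^n$ locally rigid for $n=3,4$? Can one take $\ell=1$ in Theorem \ref{main}(1)? Are the actions of mapping class groups on smooth compact character varieties locally rigid?
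\end{question}

\end{document}
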